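\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\X}{\mathcal X}
\newcommand{\XX}{\overline{\mathcal X}}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
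\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cores}{cores}
\begin{document}
\title{Special divisors and Frobenius traces of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a principally polarized abelian surface over a number field with exactly one real place. We prove that a power of Frobenius, of exponent at most six, has trace zero at infinitely many primes, provided that $A$ has no place of one explicit supersingular type. The endomorphisms of $A$ and its remaining bad reduction are arbitrary. Under conditions at $2$ and at infinity, Frobenius itself has trace zero infinitely often. The proof uses a reciprocity law modulo two for special divisors, whose local terms are controlled by Hecke operators.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves an analogue for abelian surfaces of Elkies's theorem on supersingular primes. We intersect special divisors on the Siegel threefold with the horizontal cycle of an arbitrary rational point, and weight each intersection by the sign with which Frobenius acts on the special endomorphism. The local sums obey a reciprocity law. We show that the term at the real place cannot be balanced by finitely many of the others, unless one of them is of an exceptional type.

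\subsection{Primes of trace zero}

Let $K$ be a number field with exactly one real embedding, for example $\Q$, and let $A$ be a principally polarized abelian surface over $K$. At a place $v$ of good reduction, $\pi_v$ denotes the Frobenius endomorphism. Traces are taken on the Tate module.

We call a finite place $v\mid p$, of good or bad reduction, \emph{exceptional} if both of the following hold.
\begin{enumerate}[(a)]
\item Some element of the Weil group of $K_v$ acts on $V_\ell A$, for $\ell\ne p$, with characteristic polynomial $(T^2-p^n)^2$, where $n$ is positive and odd.
\item Some nonzero nilpotent endomorphism of $V_pA$ commutes with an open subgroup of the decomposition group at $v$.
\end{enumerate}
Condition (a) forces potentially supersingular reduction.

\begin{theorem}\label{main}
Assume that $A$ has no exceptional place. Then there are infinitely many places $v$ of good reduction such that
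\[
\Tr(\pi_v^f)=0\qquad\text{for some }1\le f\le6.
\]
At each of them, the reduction is geometrically isogenous to the square of an elliptic curve.
\end{theorem}

The real abelian surface $A_\R$ is called \emph{orthosymmetric of rank two} if its normalized period matrix has real part $\frac12\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. This holds for the Jacobian of a curve without real Weierstrass points; see \cite{GH,SS}.

\begin{theorem}\label{exact}
Assume in addition that $A_\R$ is orthosymmetric of rank two, and that at every place above $2$ the reduction of $A$ is semistable and not supersingular. Then $\Tr(\pi_v)=0$ for infinitely many $v$.
\end{theorem}

For the Jacobian of a genus two curve $C/\Q$, the last conclusion says that $\#C(\F_p)=p+1$ for infinitely many $p$. The hypothesis on exceptional places can be verified in several families.

\begin{corollary}\label{families}
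The surface $A$ has no exceptional place, so that Theorem~\ref{main} applies, in each of the following cases.
\begin{enumerate}[(1)]
\item $K=\Q$, the group $A(\Q)$ contains $(\Z/3)^2$, and $A$ is semistable at $3$.
\item Some Rosati-symmetric endomorphism of $A$ over $K$ generates $\Q\times\Q$, or a real quadratic field which is not $\Q(\sqrt p)$ for a prime $p$.
\end{enumerate}
\end{corollary}

Jacobians with the torsion in (1) form a three-parameter family \cite{BFT}.

The Lang--Trotter conjecture \cite{LT}, extended to abelian varieties by Cojocaru--Davis--Silverberg--Stange \cite{CDSS}, concerns the number of primes with a given Frobenius trace. Elkies \cite{El1,El2} proved that an elliptic curve over a field with a real place has infinitely many supersingular primes. For our fields $K$, this is the case $A=E\times E$ of Theorem~\ref{main}. His method was extended to some modular and Shimura curves, for instance by Jao \cite{Jao} and Baba--Granath \cite{BG}.

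Results in higher dimension have come from heights. Charles \cite{Ch} proved that two elliptic curves become geometrically isogenous modulo infinitely many primes, and Shankar--Tang \cite{ST} treated surfaces with real multiplication. Shankar--Shankar--Tang--Tayou \cite{SSTT} and Tayou \cite{Ta} obtained infinitely many nonsimple reductions of a general abelian surface. These arguments produce intersections with a divisor. In the Siegel threefold, the surfaces isogenous to a square form loci of codimension two, and the heights do not force a rational point to meet them. We know of no published result like Theorem~\ref{main} for a surface with geometric endomorphism ring $\Z$.

We do not settle the trace-zero problem for every abelian surface. Remark~\ref{limits} describes the two obstacles which remain.

\subsection{A reciprocity law for special divisors}

Let $\X$ be the moduli stack of principally polarized abelian surfaces over $\Z$, rigidified by $\{\pm1\}$, and let $\XX$ be its standard smooth toroidal compactification. A \emph{discriminant} will mean a positive nonsquare integer $m\equiv0,1\pmod4$. The generic point of the Humbert surface $H_m\subset\X_\Q$ has a primitive special endomorphism $y$ with $y^2=m$, unique up to sign. The Galois action on $\{\pm y\}$ is a quadratic character $\chi_m$ of the function field of $H_m$.

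Let $\D$ be the $\F_2$-vector space with basis the $H_m$. Let $\B$ be the group of Brauer classes of order dividing two which are defined on $\XX$ outside the closures of finitely many $H_m$, and whose residue along each $H_m$ is $0$ or $\chi_m$. For $b\in\B$, let $\supp b$ be the set of $m$ with nonzero residue, and put
\[
\partial b=\sum_{m\in\supp b}H_m\in\D.
\]
For a prime $r$, let $T_r$ be the Hecke correspondence given by the quotients by Lagrangian subgroups of the $r$-torsion. For a point $x$ over a number field, we write $\langle b,x\rangle_v\in\F_2$ for the invariant of $b(x)$ at $v$.

\begin{theorem}\label{reciprocity}
\begin{enumerate}[(1)]
\item The subgroup $\partial\B$ has finite index in $\D$.
\item The operators $T_r$ act on $\B$ and $\D$ and commute with $\partial$.
\item Let $b\in\B$, and let $x$ be the point of an abelian surface over a number field, not lying on $\partial b$. Then
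\begin{equation}\label{sum}
\sum_v\langle b,x\rangle_v=0.
\end{equation}
The term at a place of good reduction is zero unless some power of Frobenius sends $y$ to $-y$, for a special endomorphism $y$ of the reduction with $y^2\in\supp b$.
\end{enumerate}
\end{theorem}

Guo \cite{Guo}, following Yuan--Zhang--Zhang \cite{YZZ}, computes heights of CM cycles by splitting their intersections with special divisors into local terms, and by choosing test functions which remove the unwanted terms. We follow that plan, with \eqref{sum} in place of the height pairing and an arbitrary point in place of the CM cycle. The pairing is the Brauer--Manin pairing. The idea of obtaining a new prime from a sign at the real place is due to Elkies. In his setting the double covers are constant, and all known primes can be made to split in them. Our covers $\chi_m$ are not constant, so the bad places need a different treatment.

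\subsection{Idea of proof and organization}

Suppose that only finitely many places can contribute to \eqref{sum}. We evaluate the sum on $T_\ell T_{\ell'}b_0$, for a suitable class $b_0$ and large primes $\ell,\ell'$. The real term counts walls in the real locus. It jumps when $(\ell/\ell')^2$ passes a certain irrational number determined by the periods of $A$. We choose the data so that no finite term has this jump.

Section~\ref{classes} constructs the Brauer classes. Section~\ref{local} studies their local invariants. At a supersingular place we use compactness of the prime-to-$p$ Hecke orbit. At the other places we use the $p$-power orbit. Modulo two, only the reductions with an involution matter, as in Smith theory (compare \cite{TV}), and there are finitely many of them. Wild Brauer classes depend on a point to a finite precision (compare \cite{BN}), and Sen's ramification theorem makes this precision uniform over the orbit. A polynomial in $T_p$ then removes the local term, apart from a count of walls of rational slope at totally degenerate places. Section~\ref{comparison} compares the terms.

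\section{Brauer classes}\label{classes}

In this section, we fix notation and prove the first two parts of Theorem~\ref{reciprocity}.

\subsection{Notation and normalizations}

All abelian surfaces are principally polarized. Let $B$ be one over an algebraically closed field. A Rosati-symmetric endomorphism $\alpha$ satisfies $\alpha^2-t\alpha+n=0$, with $t,n\in\Z$ and $2t=\Tr\alpha$. The elements $y=2\alpha-t$ are the \emph{special endomorphisms}. They form a lattice $L(B)$ of rank at most five, with positive definite quadratic form
\[
\Delta(y)=y^2=t^2-4n.
\]
Thus $\Delta\equiv0,1\pmod4$, and $\Delta$ is additive modulo $2$. The same definition attaches a lattice $L(\Lambda)$ of rank five to a unimodular symplectic lattice $\Lambda$ of rank four over $\Z$ or $\Z_\ell$. Over $\Z$ it has signature $(3,2)$. By Humbert's theorem, the primitive vectors of a given discriminant form one orbit under $\mathrm{Sp}(\Lambda)$; see \cite[Chapter IX]{vdG}. In particular $H_m$ is irreducible and $\chi_m\ne0$.

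We say that an operator \emph{negates} $y$ if $y\ne0$ and it sends $y$ to $-y$.

\begin{lemma}\label{negation}
Let $B$ be defined over a finite field, with Frobenius endomorphism $\pi$. Let $\gamma$ be conjugation by $\pi$ on the geometric special endomorphisms.
\begin{enumerate}[(1)]
\item If $\gamma$ negates a vector, then $\Tr\pi=0$.
\item If a power of $\gamma$ negates a vector, then $\Tr\pi^f=0$ for some $f\le6$, and $B$ is geometrically isogenous to a square.
\item If a power of $\gamma$ negates a vector with $\Delta$ odd, then $\Tr\pi=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), we have $y^{-1}\pi y=-\pi$. In (2), the operator $\gamma$ has an eigenvalue of even order $2f$. Since the rank is at most five, $2f\le12$, and (1) applies to $\pi^f$. The characteristic polynomial of $\pi^{2f}$ is then a square. So $B$ is supersingular, or it is ordinary and isogenous to a square by Honda--Tate theory.

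For (3), let $\gamma^fy=-y$. If $f$ is even, then $y'=\gamma^{f/2}y$ is orthogonal to $y$, and $\Delta(y+y')\equiv2\pmod4$, which is impossible. Hence $f$ is odd. The vector $y-\gamma y+\cdots+\gamma^{f-1}y$ has odd $\Delta$, so it is nonzero, and $\gamma$ negates it.
\end{proof}

We use the compactification of \cite[Theorem IV.5.7]{FC} for the standard cone decomposition. The stack $\XX$ is smooth and proper over $\Z$. A semistable surface over a discretely valued field defines a point of $\XX$ over the valuation ring. Let $\mathcal C$ be the boundary stratum of toric rank one; the complement of $\X\cup\mathcal C$ has codimension two. The generic points of $\X$, of its fibers, of $\mathcal C$ and of the $H_m$ have trivial stabilizers. A real quadratic field cannot act on a torus of rank one, so the closure of $H_m$ does not meet $\mathcal C$.

We write $\Br=H^2_{\text{\'et}}(-,\Gm)$ and use purity in the following form. On a regular noetherian Deligne--Mumford stack, restriction of Brauer classes to a dense open substack is injective. It is bijective when the complement has codimension at least two, by the local theorem of \cite{Ce} and the Leray spectral sequence. A class therefore extends across a divisor if the generic points of the divisor have characteristic zero and trivial stabilizers, and the residues there vanish.

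\subsection{Construction of the classes}

Let $Y=\X_{\F_2}$. The following lemma controls ramification along this fiber.

\begin{lemma}\label{two}
The group $H^3_Y(\X,\Gm)[2]$ is finite.
\end{lemma}
\begin{proof}
Let $j:\X[1/2]\to\X$ be the inclusion. The local cohomology sheaves of $\Gm$ along $Y$ in degrees $0,1,2,3$ are $0,\Z,0,R^2j_*\Gm$. It is enough to prove that $H^1(Y,\Z/2)$ and $H^0(Y,R^2j_*\mu_2)$ are finite. For a smooth scheme over $\Z_2$, \cite[Corollary 1.4.1]{BK} gives an exact sequence of \'etale sheaves on the special fiber,
\[
0\longrightarrow\Omega^1\longrightarrow R^2j_*\mu_2\longrightarrow\Omega^2_{\log}\oplus\Omega^1_{\log}\longrightarrow0.
\]

The level three cover $Y'$ of $Y$ is a smooth scheme. It has a normal projective compactification with boundary of codimension two \cite[Theorem V.2.5]{FC}. Hence the groups $H^0(Y',\Omega^i)$ are finite. Moreover, each geometric component of $Y'$ contains a smooth projective curve which is a linear section of the compactification. Its preimage in any connected finite \'etale cover is connected, by the connectedness theorem \cite[Th\'eor\`eme 7.1]{Jo} applied to the normalization of the compactification in that cover. Thus the fundamental group of each component is topologically finitely generated. Both finiteness statements follow.
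\end{proof}

\begin{proof}[Proof of Theorem~\ref{reciprocity}(1)]
We construct a class with supports, and remove three obstructions which lie in finite groups.

\smallskip\noindent\textbf{Step 1.} Let $Z_m\to\X$ classify pairs $(B,\{\pm y\})$ with $\Delta(y)=m$. This morphism is finite and unramified. The locus where a N\'eron--Severi class on an abelian surface deforms is given by one equation, and the generic surface in every characteristic has no special endomorphism. So, \'etale locally on $\X$, the stack $Z_m$ is a disjoint union of Cartier divisors flat over $\Z$.

Let $H$ be a finite union of images of such stacks, containing that of $i:Z_m\to\X$. Local equations define a morphism $\Z[-1]\to Ri^!\Gm$, and over $\Z[1/2]$ a compatible morphism $(\Z/2)[-2]\to Ri^!\mu_2$. The choice of $y$ is an \'etale double cover of $Z_m$. Its class in $H^1(Z_m,\Z/2)$ and its Bockstein in $H^2(Z_m,\Z)$ give compatible classes
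\[
\xi'_m\in H^3_H(\X[1/2],\mu_2),\qquad \xi_m\in H^3_H(\X,\Gm)[2].
\]
Their residue is $\chi_{m'}$ along $H_{m'}$ when $m/m'$ is the square of an integer, and is zero otherwise. The resulting elements of $\D$ form a basis. By linearity we obtain $\xi'(D)$ and $\xi(D)$ for all $D\in\D$, in the limit over $H$.

\smallskip\noindent\textbf{Step 2.} The group $H^3(\X[1/2],\mu_2)$ is finite, since the stack is of finite type over $\Z[1/2]$. For $D$ in a subgroup of finite index, $\xi'(D)$ is therefore the boundary of a class in $H^2(\X[1/2]\setminus H,\mu_2)$. Let $b$ be its image in the Brauer group. The pairs $(D,b)$ obtained in this way form a group.

The boundary of $b$ in $H^3_{H\cup Y}(\X,\Gm)$ differs from $\xi(D)$ by the image of an element $\eta\in H^3_Y(\X,\Gm)$. This element is unique, since $H^2_H(\X[1/2],\Gm)=0$ by regularity. Hence $(D,b)\mapsto\eta$ is a homomorphism to the finite group of Lemma~\ref{two}. On its kernel, $b$ extends to $\X\setminus H$.

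\smallskip\noindent\textbf{Step 3.} The closure of $H$ misses $\mathcal C$. So the residue of $b$ along the boundary lies in the finite group $H^1(\mathcal C[1/2],\Z/2)$. When it vanishes as well, purity gives $b\in\B$ and $\partial b=D$.
\end{proof}

\subsection{Hecke operators}

Let $y\in L(\Lambda)$ be primitive of discriminant $m'$. A Lagrangian subgroup of $r^{-1}\Lambda/\Lambda$ defines a lattice $\Lambda'$, unimodular for $r$ times the form. Let $c_r(m',m)$ be the number of these lattices for which the primitive vector of $L(\Lambda')$ on the line $\Q y$ has discriminant $m$. We put
\[
T_rH_m=\sum_{m'}c_r(m',m)H_{m'}\in\D.
\]

\begin{lemma}\label{hecke}
The difference $T_rH_m-H_{r^2m}$ is a combination of $H_m$ and $H_{m/r^2}$. It is zero if $r\nmid2m$. In particular, a nonzero polynomial in $T_r$ is injective on $\D$.
\end{lemma}
\begin{proof}
Since $r\Lambda'\subset\Lambda\subset\Lambda'$, we have $m'/m\in\{r^2,1,r^{-2}\}$ whenever $c_r(m',m)\ne0$.

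Suppose that $m'=r^2m$, and write the order of discriminant $m$ in $\Q(y)$ as $\Z[\omega]$. Then $\alpha=r\omega$ preserves $\Lambda$, and modulo $r$ it is nonzero with square zero. It corresponds to an alternating form, so its rank modulo $r$ is two, and its image is Lagrangian. Thus $\Lambda+\omega\Lambda$ is one of the lattices $\Lambda'$. It is the only one stable under $\omega$, and $c_r(r^2m,m)=1$.

If $r\nmid2m$, then $c_r(m,m)$ counts the Lagrangians stable under $y$. Their number is $(r+1)^2$ or $r^2+1$, which is even. The last assertion follows by looking at the largest discriminant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reciprocity}(2)]
The correspondence is finite \'etale over $\Z[1/r]$. We define $T_rb$ there by pullback and corestriction. An isogeny preserves the Galois action on the line $\Q y$. So the residue of $T_rb$ along $H_{m'}$ is $\sum_{m\in\supp b}c_r(m',m)\chi_{m'}$.

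It remains to consider the generic points of $\X_{\F_r}$ and of $\mathcal C$. Let $\mathcal O$ be the local ring at one of them, and let $\mathcal O'$ be its normalization in the correspondence. Semistable reduction is preserved by isogeny, so the second projection extends to $\Spec\mathcal O'\to\XX$. The closed points map to surfaces without special endomorphisms, or to $\mathcal C$. Hence $b$ pulls back to $\Br(\mathcal O')$, and its corestriction lies in $\Br(\mathcal O)$. By purity, $T_rb\in\B$.
\end{proof}

The operators $T_r$ commute with each other. Over a local field, corestriction preserves invariants. Thus the invariant of $T_rb$ at $x$ is the sum of the invariants of $b$ at the closed points of $T_rx$.

\section{Local invariants}\label{local}

In this section, we study $\langle b,x\rangle_v$ for the point $x\in\X(K)$ of $A$, one type of place at a time. We write $G_F$ for the absolute Galois group of a field $F$.

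\subsection{Charts and the choice of discriminants}\label{charts}

For each closed point $s$ of $\XX$, we write the completion of $\XX$ at $s$ as $[\Spec R_s/\Pi_s]$. Here $\Pi_s$ is a finite group and $R_s$ is a complete regular local ring with finite residue field. If $s\in\X$, we take this field so large that all special endomorphisms at $s$ are defined over it. Then $\Pi_s$ acts on their lattice $L(s)$.

Let $F'$ be a $p$-adic field and $z\in\X(F')$. By properness, $z$ specializes to some $s$ and defines a $\Pi_s$-torsor over $F'$. We choose a component $E'$ of it. This gives a subgroup $\Gamma=\Gal(E'/F')\subset\Pi_s$ and an equivariant local homomorphism $R_s\to\mathcal O_{E'}$. We call $(s,\Gamma)$ the \emph{chart} of $z$. If the surface at $z$ is semistable, then $E'/F'$ is unramified. The Picard and Brauer groups of $R_s$ vanish, so
\[
\Br([\Spec R_s/\Gamma])=H^2(\Gamma,R_s^\times).
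\]
We call the elements of this group \emph{regular classes}. They are evaluated at $z$ through $H^2(\Gamma,\mathcal O_{E'}^\times)$.

\begin{lemma}\label{regular}
Let $z$ have chart $(s,\Gamma)$.
\begin{enumerate}[(1)]
\item If the ramification index of $E'/F'$ is odd, every regular class of order two vanishes at $z$. This holds if the surface is semistable or if $\Aut(s)$ has odd order.
\item Let $b\in\B$. Suppose that $s\in\mathcal C$, or that $s\in\X$ and no element of $\Gamma$ negates a vector $y\in L(s)$ with $\Delta(y)\in\supp b$. Then $b$ is regular on the chart.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), a Sylow $2$-subgroup of $\Gamma$ is the group of an unramified extension, and so has no higher cohomology on $\mathcal O_{E'}^\times$. The inertia subgroup of $\Gamma$ is contained in $\Aut(s)$.

In (2), the first case is clear. In the second, consider a branch of the closure of $H_m$ in $\Spec R_s$, with $m\in\supp b$. Its generic special endomorphism specializes equivariantly to a vector of discriminant $m$ in $L(s)$. By hypothesis the character $\chi_m$ is trivial on the image of this branch in $[\Spec R_s/\Gamma]$. We conclude by purity.
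\end{proof}

\begin{proof}[Proof of Theorem~\ref{reciprocity}(3)]
Equation \eqref{sum} is the reciprocity law for the Brauer group of a number field. The vanishing statement is Lemma~\ref{regular}.
\end{proof}

Suppose that $A$ has potentially good reduction at $v\mid p$, with geometric special fiber $A_v$. The group $G_{K_v}$ acts on $W_v=L(A_v)\otimes\Q$ through a finite quotient. An element of positive degree in the Weil group acts on $V_\ell A$ as a semisimple endomorphism $\pi$ of $A_v$, with $\pi^\dagger\pi=p^n$, and acts on $W_v$ by conjugation \cite{SeT}. These elements cover the finite quotient.

\begin{lemma}\label{eigenspace}
If the $(-1)$-eigenspace of such a $\pi$ on $W_v$ has dimension at least three, then $\pi$ is symmetric and has characteristic polynomial $(T^2-p^n)^2$. In particular $A_v$ is supersingular.
\end{lemma}
\begin{proof}
On the five-dimensional space $L(T_\ell A)\otimes\Q$, the element $\pi$ acts through the special orthogonal group. The multiplicity of $-1$ is even, hence equal to four. So $\pi$ acts as conjugation by a vector $y_0$ spanning the fixed line. This space generates $\End(V_\ell A)$, and therefore $\pi$ is a multiple of $y_0$. It is symmetric of trace zero, and $\pi^2=\pi^\dagger\pi=p^n$.
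\end{proof}

If complex conjugation negates a special endomorphism of $A_{\overline K}$, then $\Tr\pi_v=0$ for infinitely many $v$, by Chebotarev's theorem and Lemma~\ref{negation}. Both main theorems hold in that case. From now on we assume that
\begin{equation}\label{assumption}
\text{complex conjugation acts trivially on }L(A_{\overline K}),
\end{equation}
and that $A$ has no exceptional place. The lattice $L(A_{\overline K})$ then has rank at most two. Indeed, Section~\ref{real} shows that complex conjugation is $-1$ on a subspace of signature $(1,1)$ of the ambient space of signature $(3,2)$.

Fix a finite set $S$ of finite places containing those of bad reduction. Consider the following positive definite rational quadratic spaces:
\begin{enumerate}[(i)]
\item the space $L(A_{\overline K})\otimes\Q$;
\item the sum of two squares;
\item the $(-1)$-eigenspaces of dimension at most two of elements of $G_{K_v}$ on $W_v$, for $v\in S$ of potentially good reduction.
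\end{enumerate}
There are finitely many of them, and each has dimension at most two. Choose a prime $\ell_0\equiv-1$ modulo a sufficiently divisible integer. Then all their nonzero values have even valuation at $\ell_0$. Put
\[
\B'=\{b\in\B:\ \ord_{\ell_0}(m)\text{ is odd for all }m\in\supp b\}.
\]
This group is stable under all $T_r$. By (i), its elements are defined at $x$ and at all Hecke translates of $x$.

Finally, by a \emph{split lattice} we mean a lattice $N\subset\Q^2$ with the form $\Delta(u,w)=uw$. We write $N(m)$ for the finite set of its primitive vectors with $u,w>0$ and $uw=m$. The \emph{slope} of $y=(u,w)$ is $\sigma(y)=u/w$.

\subsection{The real place}\label{real}

Let $z$ be a real abelian surface. Complex conjugation acts on $\Lambda=H_1(z(\C),\Z)$ by an antisymplectic involution $c$. We call the isomorphism class of $(\Lambda,c)$ the \emph{type} of $z$. There are finitely many types \cite{GH,SS}.

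The eigenspaces of $c$ are dual Lagrangians. In dual rational bases, with the $(+1)$-eigenspace first, the complex structure and the vectors of $L(\Lambda)\otimes\Q$ negated by $c$ have the form
\[
J=\begin{pmatrix}0&-Q^{-1}\\Q&0\end{pmatrix},\qquad
y=\begin{pmatrix}0&-w\epsilon\\u\epsilon&0\end{pmatrix},\qquad
\epsilon=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]where $Q$ is symmetric and definite. We have $y^2=uw$, so the integral vectors of this form make up a split lattice $N_z$. A nonzero $y$ commutes with $J$ exactly when $\sigma(y)=t(z)$, where $t(z)=\det Q$. By \eqref{assumption}, \emph{the number $t(x)$ is irrational}.

Define a linear form on $\D$ by
\[
\nu_z(H_m)=\#\{y\in N_z(m):\sigma(y)>t(z)\}\pmod 2.
\]
The inequality $\sigma(y)>t(z)$ does not depend on the bases, and it is preserved by real polarized isogenies.

\begin{proposition}\label{realprop}
There is a nonzero $P_\infty\in\F_2[T_3]$ such that
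\[
\langle P_\infty b,x\rangle_\infty=\nu_x(P_\infty\partial b)\qquad(b\in\B').
\]
\end{proposition}
\begin{proof}
We first show that $\langle b,z\rangle_\infty-\nu_z(\partial b)$ depends only on $b$ and on the type of $z$, for $z$ outside $\partial b$. For a fixed type, $Q$ ranges over a connected cone, which is locally the real locus of an \'etale chart of $\X_\R$. A general path in this cone meets $\partial b$ only transversally, at points where the special lattice is $\Z y$ with $c(y)=\pm y$.

In the henselization at such a point, $b$ is the sum of an unramified class and the symbol $(\pm1,g)$. Here $g$ is a local equation of the divisor, and the sign is the sign of $c$ on $y$. So the invariant changes exactly when $c$ negates $y$. These are also the points at which $\nu_z(\partial b)$ changes.

Next, the sum of $\nu_{z'}(D)$ over the real points $z'$ of $T_3z$ is $\nu_z(T_3D)$. Indeed, for a fixed line negated by $c$, the involution $c$ permutes the Lagrangians counted by $c_3(m',m)$. The number of fixed ones has the same parity as the total.

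Finally, choose $k\ne k'$ such that $T_3^kx$ and $T_3^{k'}x$ have, modulo two, the same number of real points of each type. Then $P_\infty=T_3^k+T_3^{k'}$ has the required property.
\end{proof}

\subsection{Potentially supersingular places}

Here the divisor $\partial b$ may be forced to pass through the reduction of $x$. We therefore argue in the generic fiber.

\begin{proposition}\label{supersingular}
Let $v\in S$ be a place above $p$ of potentially supersingular reduction. There is an integer $k_v$ with the following property. If $b\in\B'$ and $p^{k_v}$ divides every element of $\supp b$, then the primes $\ell\ne p$ can be divided into finitely many classes so that
\[
\langle T_{\ell_1}T_{\ell'}b,x\rangle_v=\langle T_{\ell_2}T_{\ell'}b,x\rangle_v
\]
for all $\ell_1,\ell_2$ in the same class and all primes $\ell'\ne p$.
\end{proposition}
\begin{proof}
Put $F=K_v$, and fix $n_0\ge3$ prime to $p$. Choose a finite Galois extension $F_1/F$ over which $A[n_0]$ is rational and $A$ has good reduction with scalar Frobenius. All subgroups of $A$ of order prime to $p$ are defined over $F_1$, and $G_{F_1}$ acts trivially on $W_v$.

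\smallskip\noindent\textbf{Step 1.} We choose $k_v$. Let $\gamma\in\Gal(F_1/F)$ have a $(-1)$-eigenspace of dimension at least three on $W_v$. Let $U_\gamma$ be the lattice of vectors in $L(T_pA)$ which are fixed by $G_{F_1}$ and satisfy $\gamma y=-y$. We claim that it is anisotropic.

Otherwise it contains a nonzero $y$ with $y^2=0$. Let $\pi$ and $n$ be attached to a lift of $\gamma$ as in Lemma~\ref{eigenspace}. If $n$ is odd, then $v$ is exceptional. If $n$ is even, the symmetric involution $\pi/p^{n/2}$ decomposes $A_v$, up to isogeny, as an orthogonal product $E_1\times E_2$. By \cite[Theorem 4]{Tate}, the vector $y$ reduces to a nonzero symmetric endomorphism of $A_v[p^\infty]$ which exchanges the factors. A nonzero homomorphism between the $p$-divisible groups of two supersingular elliptic curves is an isogeny. Hence $y^2\ne0$, and the claim follows.

By compactness, $\ord_p\Delta$ is bounded on the primitive vectors of the lattices $U_\gamma$. We take $k_v$ larger than this bound.

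\smallskip\noindent\textbf{Step 2.} Let $\mathcal S$ be the set of pairs $(F',A')$, where $F\subset F'\subset F_1$ and $A'/F'$ is obtained from $A$ by a chain of Lagrangian quotients of degree prime to $p$. Write $\beta(F',A')$ for the invariant of $b$ at this point.

Each pair defines a polarized abelian scheme over $\mathcal O_{F_1}$ with a semilinear action of $\Gal(F_1/F')$. Let $\mathcal S_j$ be the finite set of isomorphism classes of the reductions of these data modulo $p^j$. We claim that $\beta$ factors through some $\mathcal S_j$.

If not, a diagonal argument gives a field $F'$ and two sequences in $\mathcal S$ on which $\beta$ takes different constant values, but which converge to the same formal abelian scheme with semilinear action. This scheme algebraizes to a surface $B/F'$. Let $X_B$ be the smooth $F'$-variety classifying surfaces with a symplectic identification of their $n_0$-torsion with $B[n_0]$. Both sequences converge to $B$ in $X_B(F')$. The Galois modules of $p^k$-torsion are locally constant on $X_B(F')$. By compactness, $T_pB\simeq T_pA$ as $G_{F'}$-modules, compatibly with the pairings up to a unit.

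Suppose that $\gamma\in G_{F'}$ negates a primitive special endomorphism $y$ of $B$ with $\Delta(y)\in\supp b$. The reduction of $B$ is equivariantly isogenous to $A_v$. So $y$ is defined over $F_1$, and by (iii) the $(-1)$-eigenspace of $\gamma$ on $W_v$ has dimension at least three. Then $y$ gives a primitive vector of $U_\gamma$ with $p^{k_v}\mid\Delta(y)$, contrary to Step~1.

Thus all residues of $b$ vanish on the henselization of $X_B$ at $B$. By purity $b$ extends to it, and becomes constant on an \'etale neighborhood of this rational point. The invariant is constant near $B$ in $X_B(F')$, a contradiction.

\smallskip\noindent\textbf{Step 3.} For $\ell\ne p$ the $\ell$-torsion is \'etale, so $T_\ell$ induces an endomorphism of the finite vector space $\F_2[\mathcal S_j]$. We classify the primes $\ell$ by this endomorphism.
\end{proof}

\subsection{The other finite places}

Let $v\in S$ be a place above $p$ which is not potentially supersingular, and put $F=K_v$. Let $\mathcal Z_k$ be the set of closed points of the finite \'etale $F$-scheme $T_p^kx$. Their residue fields are contained in $F(A[p^\infty])$.

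We recall the charts in toric rank two \cite[Chapters III--IV]{FC}. A totally degenerate surface is given by a lattice $M=\Z e_1\oplus\Z e_2$ with a symmetric multiplicative pairing $q$. Write $q_{ij}=q(e_i,e_j)$. Up to $\mathrm{GL}_2(\Z)$, there are two cones.
\begin{itemize}
\item For the cone of dimension three, the stratum is a point. The chart has monomial coordinates $t_1,t_2,t_3$.
\item For the cone of dimension two, the stratum is a torus with coordinate $q_{12}$. The boundary coordinates are $t_1=q_{11}$ and $t_2=q_{22}$.
\end{itemize}
In both cases, $\Pi_s$ acts on the monomials through a finite subgroup of $\mathrm{PGL}_2(\Z)$, and it permutes the $t_i$.

\begin{lemma}\label{finite}
Only finitely many closed points $s$ with $\Aut(s)$ of even order are specializations of points of $\bigcup_k\mathcal Z_k$. If the potential toric rank of $A$ at $v$ is two, the condition on $\Aut(s)$ can be omitted.
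\end{lemma}
\begin{proof}
In toric rank two, we need only consider the one-dimensional stratum. The coordinate $q_{12}$ of a point of $\mathcal Z_k$ is a unit, and some $p$-power of it is a monomial in the periods of $A$. Those periods lie in a fixed finite extension of $F$. So the residue of $q_{12}$ lies in a fixed finite field.

In toric rank one, $s$ is given by an elliptic curve $E$ and an extension class $P\in E$. The curves $E$ lie in one $p$-power isogeny class over $\overline\F_p$, so their $j$-invariants are conjugate. If $\Aut(s)\ne1$, then $P$ is fixed by a nontrivial automorphism of $E$. This leaves finitely many pairs $(E,P)$.

Now suppose that the reduction is potentially good. Choose a model of $A_v$ over a finite field $\F_q$ over which all endomorphisms are defined. Let $V$ be the rational Tate module of the \'etale part of $A_v[p^\infty]$. It has dimension one or two. Frobenius acts on it by a semisimple operator $\phi$ with unit eigenvalues.

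The surface $B$ at $s$ is the quotient of $A_v$ by a maximal isotropic subgroup of $A_v[p^k]$. The \'etale part of this subgroup corresponds to a lattice $T\subset V$. The multiplicative part is its annihilator, and the local-local part is determined by its order. Hence $s$ is defined over $\F_{q^j}$ when $\phi^jT=T$. It remains to bound $j$. If $\phi$ is scalar, we take $j=1$.

Otherwise $A_v$ is ordinary. There is an automorphism $g\ne\pm1$ of $B$ with $g^2=\pm1$. It acts on $V$ as an element $\ne\pm1$ of the centralizer $\Q_p[\phi]$. It cannot act as the scalar $\sqrt{-1}$. Indeed, $\Z[i]$ would then act by scalars on the Lie algebra of the canonical lift of $B$. So $B$ would be isogenous to the square of an elliptic curve, and $\phi$ would be scalar.

Thus $\Z_p[g]$ is an order in $\Q_p[\phi]$. Only finitely many such orders occur, since $g^4=1$. A fixed power of $\phi$ is a unit in all of them, and therefore preserves $T$.
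\end{proof}

\begin{lemma}\label{sen}
For a fixed chart $(s,\Gamma)$, the points of $\bigcup_k\mathcal Z_k$ with this chart induce only finitely many homomorphisms $H^2(\Gamma,R_s^\times)\to\Q/\Z$.
\end{lemma}
\begin{proof}
Let $z$ be such a point, with fields $E'/F'$ as in Section~\ref{charts}. Let $\delta$ be the valuation of the different of $E'/F'$, normalized by a uniformizer of $E'$.

\smallskip\noindent\textbf{Step 1.} We bound $\delta$ independently of $z$. Fix a finite Galois extension $F_1/F$ over which $A$ is semistable, and $a>0$ such that the upper ramification group $G_F^a$ fixes $F_1$. The surface at $z$ is semistable over $F_1F'$. Hence the group
\[
G_{F'}^{\psi(a)}=G_F^a\cap G_{F'},\qquad
\psi(a)=\int_0^a[G_F^0:G_{F'}^0G_F^h]\,dh,
\]
acts trivially on $E'$; see \cite[Section 1]{Wi} for these formulas.

Let $I$ be the inertia group of $F(A[p^\infty])/F$. By Sen's theorem \cite{Sen}, the upper ramification subgroups of this $p$-adic Lie extension are open in $I$. Since $F'$ lies in the extension, we have $\psi(a)\le a[I:I^a]$. It follows that
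\[
\delta\le|\Gamma|\bigl(1+a[I:I^a]\bigr)=:\delta_0.
\]

\smallskip\noindent\textbf{Step 2.} Let $\m$ be the maximal ideal of $\mathcal O_{E'}$. There is an element of $\m^{-\delta}$ of trace one. Averaging with it gives an operator $h$ on additive cochains of positive degree, such that $dh+hd=1$ and $h$ lowers valuations by at most $\delta$.

Let $1+c$ be a multiplicative $2$-cocycle with $c\equiv0\pmod{\m^j}$, where $j>2\delta$. Then $dc\equiv0\pmod{\m^{2j}}$. Dividing $1+c$ by the coboundary of $1+hc$ gives a cocycle congruent to one modulo $\m^{2j-2\delta}$. This process converges. Thus the map $H^2(\Gamma,1+\m^j)\to\Br(F')$ is zero.

Fix $j>2\delta_0$, and let $\m_s$ be the maximal ideal of $R_s$. Evaluation at every $z$ factors through the image of $H^2(\Gamma,R_s^\times)$ in the finite group $H^2(\Gamma,(R_s/\m_s^j)^\times)$.
\end{proof}

Let $N$ be a split lattice, and let $\omega$ be an $\F_2$-valued function on its vectors with positive coordinates. We call $\omega$ \emph{rationally stable} if it is eventually constant along every sequence which tends to infinity in a fixed class modulo $2N$ and whose slopes tend to $0$, to $\infty$, or to an irrational number.

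\begin{proposition}\label{other}
There is a nonzero $P_v\in\F_2[T_p]$ with the following properties for all $b\in\B'$.
\begin{enumerate}[(1)]
\item If the potential toric rank at $v$ is at most one, then $\langle P_vb,x\rangle_v=0$.
\item If it is two, there are finitely many split lattices $N_i$ and rationally stable functions $\omega_i$, independent of $b$, such that
\begin{equation}\label{toric}
\langle P_vb,x\rangle_v=\sum_i\sum_{m\in\supp b}\sum_{y\in N_i(m)}\omega_i(y).
\end{equation}
\end{enumerate}
If $A$ is semistable at $v$, we can take $P_v=1$.
\end{proposition}
\begin{proof}
We first remove the regular classes, and then compute what remains.

\smallskip\noindent\textbf{Step 1.} For each chart and each $k$, sum the evaluations of regular classes of order dividing two over the points of $\mathcal Z_k$ with that chart. By Lemmas~\ref{regular}(1), \ref{finite} and~\ref{sen}, the resulting family of homomorphisms takes finitely many values as $k$ varies. Choose $k\ne k'$ giving the same family, and put $P_v=T_p^k+T_p^{k'}$. Then any family of regular classes of order dividing two, one for each chart, has total invariant zero on $P_vx$. If $A$ is semistable, this already holds for $P_v=1$.

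In case (1), the class $b$ is regular on the chart of every point of $P_vx$. In toric rank one this is Lemma~\ref{regular}(2). In the potentially good case, an isogeny identifies $L(s)\otimes\Q$ equivariantly with $W_v$. The hypothesis of Lemma~\ref{regular}(2) then follows from Lemma~\ref{eigenspace} and (iii). This proves (1).

\smallskip\noindent\textbf{Step 2.} Fix a chart $(s,\Gamma)$ of toric rank two. The symmetric endomorphisms of the surface given by $(M,q)$ are the $\alpha\in\End(M)$ which are self-adjoint for $q$. Writing $y$ for the class of $\alpha$ in $\End(M)/\Z$, the condition is
\[
q^y:=q(\alpha e_1,e_2)/q(e_1,\alpha e_2)=1,
\]
and $\Delta(y)$ is the discriminant of $\alpha$. The map $y\mapsto q^y$ is an isomorphism onto the lattice of monomials. It is equivariant for $\mathrm{GL}_2(\Z)$ up to the determinant. Thus the closure of $H_m$ in the chart is the union of the reduced divisors of the functions
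\[
f_y=(1-q^y)\prod_it_i^{\max(0,-\ord_{t_i}q^y)},
\]
for the primitive $\pm y$ with $\Delta(y)=m$. On the divisor of $f_y$, the character $\chi_m$ is the character $\chi_y$ by which the stabilizer $\Gamma_y$ of $\{\pm y\}$ acts on $y$.

Let $\ord_{\ell_0}(m)$ be odd, and let $\gamma\in\mathrm{GL}_2(\Z)$ be an element of finite order stabilizing $\{\pm y\}$. If it fixes $y$, it is a root of unity in a real quadratic field, so $\gamma=\pm1$. If it negates $y$, it has trace zero. Its $(-1)$-eigenspace is the sum of two squares when $\det\gamma=1$, and this is excluded by (ii). So $\gamma$ is a reflection. Its $(-1)$-eigenlattice $N_\gamma\subset\End(M)/\Z$ is split, and it fixes $q^y$ and $f_y$.

In particular $f_y$ is invariant under $\Gamma_y$. By comparison of residues and purity,
\begin{equation}\label{symbols}
b=(\text{a regular class})+\sum_y\cores_{\Gamma_y}^{\Gamma}(\chi_y,f_y)
\end{equation}
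on the chart. The finite sum runs over representatives of the $\Gamma$-orbits of primitive pairs $\pm y$ which are negated by a reflection and satisfy $\Delta(y)\in\supp b$.

We choose these representatives as follows. Take one reflection $\gamma$ from each conjugacy class in the image of $\Gamma$, and take $y$ in the positive quadrant of $N_\gamma$. If the centralizer of $\gamma$ in this image exchanges the two axes, we keep only the half of the quadrant on one side of its fixed ray, which is rational.

\smallskip\noindent\textbf{Step 3.} By Step~1, only the symbols in \eqref{symbols} contribute to $\langle P_vb,x\rangle_v$. This gives \eqref{toric}, with $i$ running over the pairs $(z,\gamma)$ for $z\in P_vx$. On the chosen part of the quadrant, $\omega_i(y)$ is the value at $f_y(z)$ of a fixed quadratic character of the multiplicative group of a fixed local field. We put $\omega_i(y)=0$ elsewhere, and when $f_y(z)=0$.

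The valuation of $q^y(z)$ is a rational linear form in $y$. It is nonzero on both axes, since for nilpotent $y$ the monomial $q^y$ is a power of some $q(e,e)$. Along a sequence as in the definition of rational stability, this valuation tends to $+\infty$ or to $-\infty$. Modulo squares, $1-q^y(z)$ is then eventually equal to $1$ or to $-q^y(z)$, respectively.

The signs of the rational linear forms $\ord_{t_i}q^y$ also become constant, as does membership in the chosen part of the quadrant. Hence the square class of $f_y(z)$ eventually depends only on $y$ modulo $2N_\gamma$. This proves (2).
\end{proof}

\section{Comparison of the local invariants}\label{comparison}

We now build a class whose invariant is nonzero at the real place and zero at all places of $S$. The reciprocity law then produces a place outside $S$.

\subsection{The test class}

\begin{lemma}\label{slopes}
Let $N$ be a split lattice, with primitive vectors $(u_0,0)$ and $(0,w_0)$, where $u_0,w_0>0$.
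\begin{enumerate}[(1)]
\item If $m$ is sufficiently divisible, the largest and smallest slopes in $N(m)$ are $m/w_0^2$ and $u_0^2/m$.
\item Fix $m$, and let $\ell\ne\ell'$ be primes congruent to one modulo a sufficiently divisible integer. Then $N(m\ell^2\ell'^2)$ consists of the vectors $(n_1u,n_2w)$, where $(u,w)\in N(m)$ and
\[
(n_1,n_2)\in\{(\ell^2,\ell'^2),\ (\ell'^2,\ell^2),\ (\ell^2\ell'^2,1),\ (1,\ell^2\ell'^2)\}.
\]
Each of them is congruent to $(u,w)$ modulo $2N$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), we claim that a vector $(u,w)$ with $uw=m$ is primitive in $N\otimes\Z_r$ exactly when $\ord_ru=\ord_ru_0$ or $\ord_rw=\ord_rw_0$. This is clear if $N\otimes\Z_r=\Z_r^2$. At the finitely many other primes, $\ord_rm$ is large, so one of $(u,0)$ and $(0,w)$ lies in $rN\otimes\Z_r$. The claim follows. The extreme slopes therefore occur at $w=w_0$ and at $u=u_0$.

For (2), the matrix $\mathrm{diag}(n_1,n_2)$ is an automorphism of $N\otimes\Z_r$ for $r\ne\ell,\ell'$, and it is the identity on $N/2N$. At $\ell$ and at $\ell'$, a primitive vector has one coordinate which is a unit.
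\end{proof}

\begin{proposition}\label{test}
There is a class $b\in\B'$ such that
\[
\langle b,x\rangle_\infty=1,\qquad \langle b,x\rangle_v=0\quad(v\in S).
\]
Under the hypotheses of Theorem~\ref{exact}, we can choose it with all elements of $\supp b$ odd.
\end{proposition}
\begin{proof}
\textbf{Step 1.} By Theorem~\ref{reciprocity}, a nonzero $P_0\in\F_2[T_3]$ annihilates the finite module $\D/\partial\B$. Let $m_0$ be a discriminant with odd valuation at $\ell_0$, and choose $b_1\in\B'$ with $\partial b_1=P_0H_{m_0}$. Put
\[
b_0=P_\infty\Bigl(\prod_vP_v\Bigr)b_1,
\]
where $v$ runs over the places of $S$ which are not potentially supersingular.

By Lemma~\ref{hecke}, the set $\supp b_0$ is nonempty. Its elements differ from $m_0$ by factors in a finite set independent of $m_0$. Taking $m_0$ sufficiently divisible, we can thus apply Proposition~\ref{supersingular} to $b_0$ at the remaining places of $S$. We can also apply Lemma~\ref{slopes}(1) to $N_x$ and every $m\in\supp b_0$.

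Let $\mathcal Y$ be the union of the sets $N_x(m)$ for $m\in\supp b_0$. Its vectors are primitive, so their slopes are distinct. Let $\sigma_+$ and $\sigma_-$ be the largest and smallest of these slopes. Both come from the largest $m$, so $\sigma_+\sigma_-$ is the square of a rational number. Since $t=t(x)$ is irrational, the numbers $\sigma_+/t$ and $t/\sigma_-$ are different. Let $\rho_0$ be the larger one. It is irrational.

\smallskip\noindent\textbf{Step 2.} Let $\ell\ne\ell'$ be large primes, congruent to one modulo an integer $n_*$. We take $n_*$ so divisible that Lemma~\ref{slopes}(2) applies, for all $m\in\supp b_0$, to $N_x$ and to all the lattices in \eqref{toric}. By Lemma~\ref{hecke},
\[
\supp(T_\ell T_{\ell'}b_0)=\ell^2\ell'^2\supp b_0.
\]
Put $\rho=(\ell/\ell')^2$. Proposition~\ref{realprop} and Lemma~\ref{slopes}(2) give
\begin{equation}\label{jump}
\langle T_\ell T_{\ell'}b_0,x\rangle_\infty
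=\#\mathcal Y+\#\{y\in\mathcal Y:\rho>t/\sigma(y)\}+\#\{y\in\mathcal Y:\rho<\sigma(y)/t\}
\end{equation}
modulo two. Exactly one of the numbers $t/\sigma(y)$ and $\sigma(y)/t$, for $y\in\mathcal Y$, equals $\rho_0$. So the right side changes when $\rho$ passes $\rho_0$.

At a place $v\in S$ of potential toric rank two, we combine \eqref{toric} with Lemma~\ref{slopes}(2). Let $\ell,\ell'\to\infty$ with $\rho\to\rho_0$. Each vector in the sum tends to infinity in a fixed class modulo $2N_i$. Its slope tends to $0$, to $\infty$, or to a nonzero rational multiple of $\rho_0^{\pm1}$. By rational stability, $\langle T_\ell T_{\ell'}b_0,x\rangle_v$ is constant for $\ell,\ell'$ large and $\rho$ close to $\rho_0$. At the places covered by Proposition~\ref{other}(1), the invariant is zero.

\smallskip\noindent\textbf{Step 3.} Let $e$ be the number of classes in a common refinement of the partitions of Proposition~\ref{supersingular}. Fix a small $\varepsilon>0$ and then a large $X$. By the prime number theorem in progressions, $[X,(1+\varepsilon)X]$ contains $e+1$ primes congruent to one modulo $n_*$, at mutual distances at least $\varepsilon X/(2e+2)$. Two of them, $\ell_1<\ell_2$, lie in the same class. By the same theorem, there is a further prime $\ell'\equiv1\pmod{n_*}$ with
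\[
\ell_1/\ell'<\sqrt{\rho_0}<\ell_2/\ell'.
\]
By Step~2 and Proposition~\ref{supersingular}, the class $b=(T_{\ell_1}+T_{\ell_2})T_{\ell'}b_0$ has the stated invariants.

\smallskip\noindent\textbf{Step 4.} Under the hypotheses of Theorem~\ref{exact}, we take $P_v=1$ for $v\mid2$. All Hecke operators used above then have odd index, and Proposition~\ref{supersingular} is needed only at odd primes. We take $m_0=3\ell_0a^2$, where $a$ is odd and sufficiently divisible by odd primes. All discriminants which occur are congruent to one modulo four.

We only have to replace Lemma~\ref{slopes}(1). In Humbert's coordinates, a vector of $L(\Lambda)$ is an integral relation
\[
a_1\tau_1+a_2\tau_2+a_3\tau_3+a_4(\tau_2^2-\tau_1\tau_3)+a_5=0,
\qquad \Delta=a_2^2-4a_1a_3-4a_4a_5.
\]
For the given real part of $\tau$, the vectors negated by $c$ are those with $a_1=a_3=0$ and $a_2=-a_4$. On them $\Delta=a_4(a_4-4a_5)$. After a rational rescaling of the coordinates, $N_x$ is therefore the lattice of $(u,w)\in\Z^2$ with $u\equiv w\pmod4$. For $m\equiv1\pmod4$, the extreme vectors of $N_x(m)$ are $(m,1)$ and $(1,m)$. So $\sigma_+\sigma_-$ is again a rational square, and the rest of the argument is unchanged.
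\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume \eqref{assumption}. Suppose that only finitely many good places have a special endomorphism negated by a power of Frobenius. Let $S$ consist of these places and the bad places, and take $b$ from Proposition~\ref{test}. The terms of \eqref{sum} at finite places outside $S$ vanish by Theorem~\ref{reciprocity}(3), and complex places contribute nothing. There is exactly one real place, so the sum is one. This is a contradiction, and Lemma~\ref{negation}(2) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
We may again assume \eqref{assumption}. Suppose that $\Tr\pi_v=0$ for only finitely many $v$. Let $S$ consist of these places, the bad places and the places above $2$. Take $b$ from Proposition~\ref{test} with odd support. By Lemma~\ref{negation}(3) and Theorem~\ref{reciprocity}(3), its invariants at finite places outside $S$ vanish. This contradicts \eqref{sum} as before.
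\end{proof}

\begin{proof}[Proof of Corollary~\ref{families}]
We show that condition (a) fails at every place.

In (1), the rational subgroup $(\Z/3)^2$ is Lagrangian, since $\Q$ contains no primitive cube root of unity. For $p\ne3$, an element as in (a) would give
\[
(T^2-p^n)^2\equiv(T-1)^2(T-p^n)^2\pmod3.
\]
Setting $T=1$ gives $p^n\equiv1$, and then setting $T=-1$ gives a contradiction. For $p=3$, condition (a) and semistability would give good supersingular reduction. This is impossible, because torsion injects into the special fiber over $\Z_3$.

In (2), let $y\ne0$ be the corresponding special endomorphism, and let $\pi$ be as in (a). Then $\pi^2=p^n=\pi^\dagger\pi$, so $\pi\in W_v$. Hence $\pi y+y\pi$ is a rational scalar. Since $\pi$ commutes with $y$, we get $y\in\Q\pi$. Thus $\Q[y]\simeq\Q(\sqrt p)$, contrary to the hypothesis.
\end{proof}

We close by locating the two restrictions in our results.

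\begin{remark}\label{limits}
The absence of exceptional places is used only in Step~1 of Proposition~\ref{supersingular}. If some $U_\gamma$ is isotropic, it has primitive vectors with discriminant divisible by arbitrarily high powers of $p$. The closure of the Hecke orbit may then meet a branch on which the residue is nontrivial. The local term involves the parity of $p$-adic distances to that branch, and we cannot show that it fails to reproduce the jump in \eqref{jump}. Theorem~\ref{main} is not proved for such surfaces.

The exponent $f$ appears because a vector of even discriminant can be negated by a power of Frobenius which is not the first. We use even discriminants for the other real types, and to remove the terms at bad places above $2$. Under the hypotheses of Theorem~\ref{main} alone, we do not obtain $f=1$.
\end{remark}

\end{document}
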